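\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand\E{\mathrm{E}}
\newcommand\pr{\mathrm{P}}
\newcommand\Var{\mathrm{Var}}
\newcommand\Po{\mathrm{Po}}
\newcommand\cP{\mathcal{P}}
\newcommand\cR{\mathcal{R}}
\newcommand\cE{\mathcal{E}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\one{\mathbf{1}}
\newcommand\eps{\varepsilon}
\newcommand\dep{\mathrm{depth}}
\newcommand\av[1]{\langle #1\rangle}
\newcommand\Zv{Z_{\mathrm v}}

\begin{document}

\title{Replica symmetry breaking of unbounded depth\\ at the hypergraph 2-colorability threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The cavity method provides a hierarchy of upper bounds on the threshold of a random constraint satisfaction problem, indexed by the number of steps of replica symmetry breaking. For random $k$-SAT, Achlioptas and Vorobyev recently proved that this hierarchy collapses: its first step, survey propagation, is exact. We prove that for random hypergraph $2$-coloring with two edge sizes it does not collapse to \emph{any} bounded number of steps. For every $L$ and all large enough $K$, a suitable random hypergraph with edges of sizes $3$ and $K$ ceases to be $2$-colorable a constant factor below every $L$-step bound. The cause lies in the condensation phase. We show that just beyond the condensation transition, no formula with finitely many steps gives the number of $2$-colorings of the random $3$-uniform hypergraph. Both results also hold for random NAE-SAT.
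\end{abstract}

\section{Introduction and results}\label{Sec_Intro}

Shortly before a random constraint satisfaction problem becomes unsatisfiable, its number of solutions typically drops exponentially below its expectation. Coja-Oghlan and Zdeborov\'a~\cite{COZ} established this \emph{condensation transition} for random hypergraph $2$-coloring, and they identified the condensation phase as the obstacle to finding the precise threshold. Statistical mechanics proposes to overcome the obstacle by \emph{replica symmetry breaking}~\cite{MP}, a scheme that can be carried out with any number $L$ of steps.

So far one step has sufficed. It yields the thresholds of random regular NAE-SAT and of random $k$-SAT for large $k$~\cite{DSSnae,DSS}, and indeed of random $k$-SAT for every $k\geq3$~\cite{AV}. This is remarkable, because away from the threshold the one-step solution can be unstable~\cite{BSZ,MPR}. One might therefore hope that a single step, or at least a bounded number of steps, locates the threshold of every problem of this kind. In this paper we show that this hope is false, even for hypergraph $2$-coloring.

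Let $H(n,r)$ be the hypergraph on $\{1,\ldots,n\}$ with $\lfloor rn\rfloor$ random edges of size $3$. Let $H_K(n,r,c)$ be obtained by adding $\lfloor c2^{K-1}n\rfloor$ random edges of size $K$. We speak of \emph{short} and \emph{long} edges. The vertices of all edges are drawn uniformly and independently. (The model without repetitions arises by conditioning on an event of probability $\Omega(1)$.) A \emph{$2$-coloring} assigns colors $\pm1$ to the vertices so that no edge is monochromatic, and $Z(H)$ is the number of $2$-colorings of $H$. In the \emph{signed model}, better known as random NAE-SAT, each occurrence of a vertex in an edge carries a random sign by which its color is multiplied. Our results hold in both models. We write `w.h.p.' for `with probability tending to one as $n\to\infty$'.

\smallskip\noindent{\bf\em The M\'ezard--Parisi hierarchy.}
An \emph{$L$-step trial} $\pi$ consists of numbers $0<m_1<\cdots<m_L<1$ and a measurable function $x=x(\omega_0,\ldots,\omega_L)\in[-1,1]$ of independent uniform variables. We require that $x$ contain as a factor a uniformly random sign, which is part of $\omega_0$ and independent of everything else. In the signed model this is no restriction. Put
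$$\eta^\pm=(1\pm x)/2,\qquad h=\mathrm{artanh}\,x,$$
and call $\pi$ \emph{proper} if $\E|h|<\infty$. Independent copies of $x$ are called \emph{inputs}.

Let $X$ be a function of a possibly random number of inputs. Let $\cF_j$ be generated by this number and by the variables $\omega_0,\ldots,\omega_j$ of all inputs, and write $\E_j=\E[\,\cdot\,|\cF_j]$. Define
\begin{equation}\label{eqrec}
X_L=X,\qquad X_{j-1}=\frac1{m_j}\ln\E_{j-1}\exp(m_jX_j),\qquad\cR[X]=\E X_0.
\end{equation}
With $\psi(x_1,\ldots,x_k)=1-\prod_i\eta_i^+-\prod_i\eta_i^-$ and $D=\Po(3r)$, the M\'ezard--Parisi functional of $H(n,r)$ is
\begin{equation}\label{eqP}
\cP(\pi)=\cR[\ln\Zv]-2r\,\cR[\ln\psi(x_1,x_2,x_3)],\qquad\Zv=\sum_{s=\pm1}\prod_{a=1}^D\psi(s,x_{a1},x_{a2}).
\end{equation}
To obtain the functional $\cP_{K,c}$ of $H_K(n,r,c)$, insert $\Po(Kc2^{K-1})$ further factors $\psi(s,x_{a1},\ldots,x_{a,K-1})$ with fresh inputs into the product, and subtract $(K-1)c2^{K-1}\cR[\ln\psi(x_1,\ldots,x_K)]$. Taking infima over proper $L$-step trials, we set
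$$F_L(r)=\inf_\pi\cP(\pi),\qquad c_L(r,K)=\inf\{c\geq0:\inf_\pi\cP_{K,c}(\pi)<0\}.$$
Both quantities are non-increasing in $L$. By the interpolation method, w.h.p.\ $\ln Z(H(n,r))\leq(F_L(r)+o(1))n$, and w.h.p.\ $H_K(n,r,c)$ is not $2$-colorable if $c>c_L(r,K)$.

The zero temperature trials of~\cite{PanSAT} are limits of ours: given energy gaps $g$ and parameters $y_j$, take $x=\tanh(\beta g/2)$ and $m_j=y_j/\beta$, and let $\beta\to\infty$. In particular, the survey propagation bound is at least $c_1(r,K)$.

\smallskip\noindent{\bf\em The hierarchy does not collapse.}
Our main result is the following.

\begin{theorem}\label{Thm_thr}
There is $\eps_0>0$ such that for every $3/2<r<3/2+\eps_0$ and every $L\geq0$ there exist $0<c_-<c_+$ and $K_0$ such that for all $K\geq K_0$ the following two statements hold.
\begin{enumerate}
\item If $c\geq c_-$, then w.h.p.\ $H_K(n,r,c)$ is not $2$-colorable.
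\item We have $c_L(r,K)\geq c_+$.
\end{enumerate}
\end{theorem}

Since $c_\pm$ do not depend on $K$, every $L$-step bound overestimates the critical density of long edges by a constant factor, that is, by $\Omega(2^K)$. By comparison, in the $K$-uniform case even the first moment bound is accurate up to an additive constant~\cite{AM}.

\smallskip\noindent{\bf\em The condensation phase has infinitely many steps.}
Theorem~\ref{Thm_thr} derives from a property of the plain $3$-uniform hypergraph. Its condensation transition occurs at $r=3/2$ (see~\cite{AM,Gu}). For large edge sizes the condensation phase is predicted to be described by one step~\cite{pnas}, and in random regular NAE-SAT this is a theorem~\cite{NSS,SSZ}. For edges of size three, no finite number of steps will do.

\begin{theorem}\label{Thm_inf}
There is $\eps_0>0$ such that for every $3/2<r<3/2+\eps_0$,
$$F_0(r)>F_1(r)>F_2(r)>\cdots>0.$$
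In particular, for every $L$ there is $\zeta>0$ such that w.h.p.\ $\ln Z(H(n,r))<(F_L(r)-\zeta)n$.
\end{theorem}

\noindent{\bf Discussion.}
The link between the two theorems is that long edges act on the $2$-colorings of $H(n,r)$ like a random thinning, in which each coloring survives with probability about $e^{-cn}$. They thereby turn an entropy into a threshold. The difficulty is to prove that the $L$-step functional behaves in the same way, uniformly over all trials.

To prove Theorem~\ref{Thm_inf} we split the last step of an optimal trial in two, and let each input use the earlier half with probability $u$. The first variation of the functional is a function $f(u)\leq0$ with double zeros at $u=0$ and $u=1$. Near the transition $f$ is almost a quartic polynomial. Its cubic coefficient forces $m_L$ to be small, and then its quartic coefficient forces $f(1/2)>0$.

We do not compute $\eps_0$ or $K_0$, and we neither prove nor need that $\lim_LF_L(r)$ is the true growth rate of $Z$. In the unsigned model our statements concern trials whose law is invariant under swapping the colors, although an individual input may well prefer one color. Finally, in Theorem~\ref{Thm_thr} the size $K$ depends on $L$. The stability analysis of~\cite{GDSZ} suggests that one model defeats all $L$ at once.

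\begin{conjecture}
The $2$-colorability threshold of $H(n,r)$ is strictly smaller than $\inf\{r:F_L(r)<0\}$ for every $L$.
\end{conjecture}

\section{Related work}

The condensation transition was predicted in~\cite{pnas} and first established in~\cite{COZ}. Its location is now known for many symmetric problems~\cite{CKM,Gu} and for random $k$-SAT with large $k$~\cite{HLY}. Limiting thresholds exist for random $k$-SAT~\cite{Carenini}, and for $k$-uniform hypergraph $2$-coloring and NAE-SAT~\cite{Zakharov}.

The interpolation bounds are due to Franz and Leone~\cite{FL} and Panchenko and Talagrand~\cite{PT}. At positive temperature the infimum over all $L$ is exact for a class of models that includes random $k$-SAT~\cite{OpenAI,PanMP}. Panchenko~\cite{PanSAT} deduced a formula for the $k$-SAT threshold and asked whether one step suffices, as predicted in~\cite{MPZ}. Achlioptas and Vorobyev~\cite{AV} proved that it does. Theorem~\ref{Thm_thr} shows that their theorem is not an instance of a general principle.

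The closest prediction is that of Gabri\'e, Dani, Semerjian and Zdeborov\'a~\cite{GDSZ}. They found by non-rigorous means that the one-step solution is unstable at the $2$-colorability threshold of $3$- and $4$-uniform hypergraphs. Rigorously, the failure of one step is known for random regular NAE-SAT far inside the unsatisfiable phase~\cite{BSZ}. The need for infinitely many steps has been proved for the fully connected Sherrington--Kirkpatrick model~\cite{ACZ,Lopatto}. Those proofs use the Parisi differential equation, which is not available for sparse hypergraphs.

We use several earlier ideas. Testing a trial by inserting a step is classical~\cite{ACZ,BSZ,MPR}. The balance between cubic and quartic terms comes from Parisi's analysis near the critical temperature~\cite{Parisi}. Proposition~\ref{Prop_RS} is a sparse relative of the fact that a zero-field Parisi measure has the origin in its support~\cite{AC}. Lemma~\ref{Lemma_leaf} is an information contraction in the spirit of~\cite{EKPS,Gu}, and thinned trials appear in~\cite{AV}. The view of long edges as a random thinning goes back to Derrida~\cite{Derrida}, and the two-round first moment argument is as in~\cite{COZ}.

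\section{Preliminaries}

Throughout, $3/2\leq r\leq1.51$, $m_0=0$ and $m_{L+1}=1$. The operation $\cR$ is monotone, it is additive over independent summands, and $\E_jX\leq X_j\leq\ln\E_je^X$. We will often use that
\begin{equation}\label{eqpsilow}
\psi(x_1,\ldots,x_k)\geq\tfrac12e^{-2|h_i|}\qquad\mbox{for each }i.
\end{equation}

For $0<b\leq1$ let $\psi_b=1-b(1-\psi)$, and let $\cP_b$ be~(\ref{eqP}) with $\psi_b$ in place of $\psi$. We write $\cP_b=V_b+2r\cE_b$, where $V_b=\cR[\ln\Zv]$ and $\cE_b=-\cR[\ln\psi_b(x_1,x_2,x_3)]$. For proper $\pi$ we have $\cP_b(\pi)\to\cP(\pi)$ as $b\to1$. Let $F_{L,b}$ be the infimum of $\cP_b$ over all $L$-step trials.

For $b<1$ this infimum is attained by a trial with at most $L$ steps. Indeed, $\cP_b$ depends on $x$ only through its nested conditional laws, which form a compact set. It is jointly continuous in these laws and in $0\leq m_1\leq\cdots\leq m_L\leq1$, where $m_j=0$ stands for an ordinary expectation. Steps with equal parameters can be merged. A step with $m_L=1$ can be removed by replacing $x$ with $\E_{L-1}x$, because $\psi_b$ and $\Zv$ are affine in each input.

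\smallskip\noindent{\bf\em Cascades.}
Let $(v_\alpha)_{\alpha\in\mathbb N^L}$ be the Ruelle probability cascade with parameters $m_1,\ldots,m_L$, and let $\av\cdot$ denote the average with respect to it. For each input, attach independent uniform marks to the nodes of the tree with leaf set $\mathbb N^L$. Evaluating $x$ along the path to a leaf defines $x(\alpha)$. We need two standard facts~\cite{BS,PanBook}.
\begin{description}
\item[C1.] $\cR[X]=\E\ln\av{e^X}$.
\item[C2.] Reweight the leaves by $e^{X(\alpha)}$ and normalize. Up to relabeling the tree, the new weights again form a cascade. They are independent of the marks, whose conditional law at depth $j$ now has density $W_j=\exp(m_j(X_j-X_{j-1}))$.
\end{description}

The \emph{shape} $\tau$ of leaves $\alpha_1,\ldots,\alpha_t$ records the depth of the last common ancestor of each pair. We let $|\tau|=t$, and we let $\dep(\tau)$ be the depth of the last common ancestor of all $t$ leaves, with $\dep(\tau)=L+1$ if $t=1$. Let $\mu_t$ be the law of the shape of $t$ samples from the cascade and let $\mu=\sum_t\mu_t/t$. The weights at depth $j$ are Poisson--Dirichlet with parameter $m_j$. Hence
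\begin{equation}\label{eqmu}
\mu(\dep\geq j)=\sum_{t\geq1}\frac1{t!}\prod_{i=1}^{t-1}(i-m_j)=\frac1{m_j}\qquad(1\leq j\leq L+1).
\end{equation}
The \emph{moments} of a trial are $\pi(\tau,s)=\E\prod_i\eta^{s_i}(\alpha_i)$ for $s\in\{\pm1\}^{|\tau|}$. For each $\tau$ they form a probability distribution that is invariant under $s\mapsto-s$. We abbreviate $\int f=\int\sum_sf(\tau,s)\,d\mu(\tau)$. Expanding the logarithm in {\bf C1} gives
\begin{equation}\label{eqedge}
-\cR[\ln\psi_b(x_1,\ldots,x_k)]=\int b^{|\tau|}\pi^k.
\end{equation}

A \emph{vertex} is a pair $Z^+,Z^-$ of bounded non-negative functions of the marks with $Z=Z^++Z^->0$. Its \emph{Gibbs measure} gives $(\alpha,s)$ weight proportional to $v_\alpha Z^s(\alpha)$. Its \emph{output} $\nu$ is the trial $(Z^+-Z^-)/Z$, with the marks distributed as in {\bf C2} for $X=\ln Z$. Thus, $t$ samples from the Gibbs measure have a shape $\tau$ with law $\mu_t$ and colors with law $\nu(\tau,\cdot)$. We denote the output of the vertex in~(\ref{eqP}) by $T\pi$.

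A \emph{factor} is a function $1-p(\alpha,s)\in(0,1]$ by which $Z^s(\alpha)$ gets multiplied. The \emph{moments} of a Poisson family of factors are $\rho(\tau,s)=\E\sum_p\prod_ip(\alpha_i,s_i)$. We also allow families in which each node of a fixed depth has its own independent Poisson collection of factors, acting only on the leaves below it.

\begin{lemma}\label{Lemma_Po}
Let $V(\rho)$ be the value of $\cR[\ln Z]$ after multiplying a given vertex by an independent Poisson family with moments $\rho$. If $\int\max_s\rho_i(\tau,s)\,d\mu<\infty$ for $i=0,1$, then
$$V(\rho_1)-V(\rho_0)=-\int_0^1\Big(\int(\rho_1-\rho_0)\nu_t\Big)dt.$$
Here $\nu_t$ is the output when the two families have $1-t$ and $t$ times their respective intensities.
\end{lemma}
\begin{proof}
Give each factor a uniform time in $[0,1]$, at which it is removed (first family) or inserted (second family). Each leaf sees finitely many changes, so $\ln\av Z$ moves only by jumps. Inserting a factor causes the jump $\ln(1-\bar p)=-\sum_{k\geq1}\bar p^{\,k}/k$, where $\bar p$ is the Gibbs average of $p$. Now apply the Mecke formula and {\bf C2}.
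\end{proof}

The integrability condition holds in all our applications, by~(\ref{eqpsilow}) and~(\ref{eqedge}) or because $b<1$. Two trials with the same parameters can be mixed by letting $\omega_0$ choose between them. The short edges have moments $3rb^{|\tau|}\pi^2$, so
\begin{equation}\label{eqvar}
\frac d{dt}\cP_b((1-t)\pi+t\pi')\Big|_{t=0}=6r\int b^{|\tau|}(\pi'-\pi)\,\pi\,(\pi-T\pi).
\end{equation}

\begin{lemma}\label{Lemma_fix}
Suppose that $b<1$ and $\pi$ minimizes $\cP_b$ among the trials with its parameters. Then $\pi$ and $T\pi$ have the same moments. The same is true for a minimizer of $\cP$ among proper trials, provided that $T\pi$ is proper.
\end{lemma}
\begin{proof}
With $\pi'=T\pi$, (\ref{eqvar}) gives $\int b^{|\tau|}\pi(\pi-T\pi)^2\leq0$. Every shape has positive measure. Hence the probability distributions $\pi(\tau,\cdot)$ and $T\pi(\tau,\cdot)$ agree on the support of the former, and thus everywhere.
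\end{proof}

In this situation we write $\pi=T\pi$. The moments determine the joint law of $x$ on any finite set of leaves.

Let $Z_b(H)$ be the sum over all $\sigma\in\{\pm1\}^n$ of $(1-b)^{\#\{\text{monochromatic edges}\}}$. For $b<1$, Azuma's inequality shows that $\ln Z_b$ deviates from its mean by $\Omega(n)$ only with probability $e^{-\Omega(n)}$. We recall the interpolation bound with its proof, because we need two variants.

\begin{lemma}[\cite{FL,PT}]\label{Lemma_int}
For $b<1$ and any trial, $\E\ln Z_b(H(n,r))\leq(\cP_b(\pi)+o(1))n$.
\end{lemma}
\begin{proof}
Consider the system on $\{\pm1\}^n\times\mathbb N^L$ with weights $v_\alpha$, with $\Po(trn)$ edges, and with $\Po(3r(1-t))$ factors $\psi_b(\sigma_v,x_1(\alpha),x_2(\alpha))$ at each vertex $v$. Let $n\phi(t)$ be its expected log-partition function, so that $\phi(0)=V_b(\pi)$. Given samples $\sigma^1,\ldots,\sigma^{|\tau|}$, let $Q(s)$ be the fraction of vertices with color pattern $s$. In the signed model, symmetrize $Q$ under $s\mapsto-s$. By the expansion used above and by convexity,
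$$\phi'(t)=-r\int b^{|\tau|}\E[Q^3-3Q\pi^2\,|\,\tau]\leq2r\int b^{|\tau|}\pi^3.$$
Passing from a Poisson to a fixed number of edges costs $o(n)$.
\end{proof}

The same proof covers several edge sizes. As $Z\leq Z_b$, concentration and the limit $b\to1$ yield the bounds stated in Section~\ref{Sec_Intro}. The proof also allows \emph{blank} inputs with $\eta^+=\eta^-=0$. Finally, it allows additional \emph{parity constraints} of weight $1+J\sigma_{v_1}\sigma_{v_2}\sigma_{v_3}\sigma_{v_4}/2$ with random signs $J$. For these, only even numbers of samples contribute, and one uses the convexity of the fourth power of $n^{-1}\sum_v\prod_i\sigma^i_v$.

\begin{lemma}\label{Lemma_slack}
There is an absolute constant $\kappa_0>0$ such that $\cP_b(\pi)\geq\kappa_0\cE_b(\pi)$ for all trials if $b<1$, and for all proper trials if $b=1$. In particular, $F_L(r)\geq\kappa_0/4$.
\end{lemma}
\begin{proof}
Random NAE-$3$-SAT is satisfiable w.h.p.\ at densities below $1.514$~\cite{ACIM}. Thus $\E\ln Z_b\geq-o(n)$ in the signed model of density $r'=1.513$. Let $t=\sqrt{r/r'}$, and let $\omega_0$ declare each input blank with probability $1-t$. At density $r'$ this thinned trial has vertex term $V_b(\pi)$ and edge term $2r't^3\cE_b(\pi)=2rt\cE_b(\pi)$. Hence Lemma~\ref{Lemma_int} gives $\cP_b(\pi)\geq2r(1-t)\cE_b(\pi)$. Now let $b\to1$, and note that the shape with $|\tau|=1$ contributes $1/4$ to $\cE_1$.
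\end{proof}

\section{The long edges: proof of Theorem~\ref{Thm_thr}}

\subsection{Outline}

In this section we assume Theorem~\ref{Thm_inf} and the fact that $F_{L,b}\to F_L$ as $b\to1$. Both are proved in Section~\ref{Sec_inf}, which does not use the present section. The main step is the following.

\begin{proposition}\label{Prop_long}
Let $r$ be as in Theorem~\ref{Thm_inf}, let $L\geq0$ and let $0<\kappa<1/2$. If $K$ is large enough, then $\cP_{K,c}(\pi)\geq0$ for all $0\leq c\leq F_L(r)-2\kappa$ and all proper $L$-step trials $\pi$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{Thm_thr}]
By Theorem~\ref{Thm_inf} we can choose $F_{L+1}<c_-<c_+<F_L$. Proposition~\ref{Prop_long} gives the second assertion. For the first, expose the short edges. W.h.p.\ they leave at most $\exp((F_{L+1}+o(1))n)$ colorings. Each of these survives a long edge with probability at most $1-2^{1-K}$, and hence survives all long edges with probability $O(e^{-cn})$. Markov's inequality completes the proof.
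\end{proof}

Fix a proper $L$-step trial $\pi$ and write $\cE=\cE_1(\pi)$. In the rest of this section $o(\cdot)$ refers to $K\to\infty$, uniformly in $\pi$ and $c$. Note that $c\leq\ln2$. Let $N=Kc2^{K-1}$ and
$$a_\tau=2\pi(\tau,(+,\ldots,+))\in[0,1],\qquad A_j=Kc\int_{\dep\geq j}a_\tau^{K-1}d\mu\qquad(0\leq j\leq L+1).$$
Let $V$ be the vertex term of $\cP_{K,c}(\pi)$. Keeping only the two constant patterns $s$ in~(\ref{eqedge}), we get $\int a_\tau^3\,d\mu\leq4\cE$ and
\begin{equation}\label{eqsplit}
\cP_{K,c}(\pi)\geq V+A_0+2r\cE-c\int\varphi(a_\tau)\,d\mu,\qquad\varphi(a)=Ka^{K-1}-(K-1)a^K\in[0,1].
\end{equation}

The number $A_0$ is the cost of the long edges for a vertex whose color is fixed in advance. We need to measure how much the vertex gains by choosing its color at step $j$ instead. Apply~(\ref{eqrec}) to $X=\ln(1-\eta_1^+\cdots\eta_{K-1}^+)$ and put $w_j=-X_j\geq0$. For given $j$, let $Y^+,Y^-$ be independent sums of $\Po(N)$ independent copies of $w_j$, and let
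\begin{equation}\label{eqgamma}
\gamma_j=\frac1{m_j}\ln\frac{\E\exp(-m_j\min(Y^+,Y^-))}{\E\exp(-m_jY^+)},\qquad\gamma_0=\E Y^+-\E\min(Y^+,Y^-).
\end{equation}
Then $0\leq m_j\gamma_j\leq\ln2$. Further, for $1\leq j\leq L$ let
$$V^{(j)}(\pi)=\cR\Big[\ln\prod_{a\leq D}\psi(\sigma,x_{a1},x_{a2})\Big],$$
where $\sigma$ is a uniformly random color that is revealed at step $j$.

\begin{lemma}\label{Lemma_comp}
We have
\begin{align}
V+A_0&\geq V_1(\pi)+e^{-3r}(\gamma_j-\ln2)_+-o(\cE)&&(0\leq j\leq L),\label{eqcomp1}\\
V+A_0&\geq V^{(j)}(\pi)+\gamma_j-o(\cE)&&(1\leq j\leq L).\label{eqcomp2}
\end{align}
\end{lemma}

\begin{lemma}\label{Lemma_aux}
For $1\leq j\leq L$ we have $V^{(j)}(\pi)+2r\cE\geq(F_L-\ln2)/m_j$.
\end{lemma}

\begin{lemma}\label{Lemma_CP}
If $0\leq j\leq L$ and $m_j\gamma_j\leq\ln2-\kappa$, then $A_j-A_{j+1}\leq C_\kappa\sqrt K\gamma_j$, where $C_\kappa$ depends only on $\kappa$.
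\end{lemma}

\begin{proof}[Proof of Proposition~\ref{Prop_long}]
Let $\ell$ be the least $j\in\{1,\ldots,L\}$ with $m_j\gamma_j>\ln2-\kappa$, and let $\ell=L+1$ if there is none. Put $\gamma=\max_{j<\ell}\gamma_j$. Distinguishing whether or not $1-a\leq K^{-3/4}$, we find
$$\varphi(a)=a^{K-1}(1+(K-1)(1-a))\leq2K^{1/4}a^{K-1}+o(1)a^3.$$
We use this bound for shapes of depth less than $\ell$, and $\varphi\leq1$ for the others. By~(\ref{eqmu}) and Lemma~\ref{Lemma_CP},
\begin{equation}\label{eqphi}
c\int\varphi(a_\tau)\,d\mu\leq\frac c{m_\ell}+2K^{-3/4}(A_0-A_\ell)+o(\cE)\leq\frac c{m_\ell}+o(\gamma+\cE).
\end{equation}
If $\ell\leq L$, then (\ref{eqsplit}), (\ref{eqcomp2}), (\ref{eqphi}) and Lemma~\ref{Lemma_aux} yield
\begin{equation}\label{eqfirst}
\cP_{K,c}(\pi)\geq\frac{F_L-\kappa-c}{m_\ell}-o(\gamma+\cE)\geq\frac\kappa{m_\ell}-o(\gamma+\cE).
\end{equation}
If $\ell=L+1$, the same bound follows from~(\ref{eqcomp1}) and $\cP(\pi)\geq F_L$. On the other hand, (\ref{eqsplit}), (\ref{eqcomp1}), (\ref{eqphi}) and Lemma~\ref{Lemma_slack} yield
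\begin{equation}\label{eqsecond}
\cP_{K,c}(\pi)\geq\kappa_0\cE+e^{-3r}\gamma-\frac2{m_\ell}-o(\gamma+\cE).
\end{equation}
Adding $\kappa/2$ times~(\ref{eqsecond}) to~(\ref{eqfirst}) cancels $1/m_\ell$. What remains on the right is positive for large $K$.
\end{proof}

\subsection{Proof of Lemma~\ref{Lemma_comp}}

The long edges form a Poisson family with moments $N\pi^{K-1}$. On the two constant patterns these equal $Kca_\tau^{K-1}$. If $s$ is not constant, say $s_1\neq s_2$, then
$$\pi(\tau,s)\leq\tfrac14\big(1-\E[x(\alpha_1)x(\alpha_2)]\big)\leq\tfrac14.$$
Hence, in Lemma~\ref{Lemma_Po} the non-constant patterns contribute at most $N4^{4-K}\cE=o(\cE)$.

We compare the long edges with the following family. For each color $s_0$, each node of depth $j$ receives $\Po(N)$ factors $1-\one\{s=s_0\}\eta_1^{s_0}\cdots\eta_{K-1}^{s_0}$. Their inputs are fresh, with $\omega_0,\ldots,\omega_j$ all sampled at that node. This family has moments $Kca_\tau^{K-1}\one\{\dep(\tau)\geq j\}$ on the constant patterns, and zero on the others. Let $V'$ be the vertex term when it replaces the long edges. Since each $\nu_t(\tau,\cdot)$ is a probability distribution, Lemma~\ref{Lemma_Po} gives
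\begin{equation}\label{eqtwo}
V+A_0\geq V'+A_j-o(\cE),\qquad V+A_0\geq V_1(\pi)-o(\cE).
\end{equation}
The second bound is the comparison with the empty family. Both bounds also hold conditionally on $D$.

Applying Lemma~\ref{Lemma_Po} to the new family at the vertex $Z^+=1$, $Z^-=0$, we see that $-A_j=m_j^{-1}\ln\E e^{-m_jY^+}$, to be read as $-\E Y^+$ if $j=0$. Put $G_m(w)=(1-e^{-mw})/m$ and $G_0(w)=w$. Then
\begin{equation}\label{eqA}
A_j=N\,\E G_{m_j}(w_j),\qquad A_{j+1}=N\,\E G_{m_{j+1}}(w_j)\qquad(0\leq j\leq L).
\end{equation}
For $j<L$ the second identity follows from the first and~(\ref{eqrec}). For $j=L$ both sides equal $Kc$.

Let $U^s$ be the value at step $j$ of the recursion for $\ln\prod_{a\leq D}\psi(s,x_{a1},x_{a2})$. By monotonicity and additivity, the recursion for $V'$ has value at least $\max_s(U^s-Y^s)$ at step $j$. Choose the color with the smaller $Y^s$, breaking ties at random. For $j\geq1$, averaging over $Y^\pm$ gives
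$$\E_Ye^{m_j\max_s(U^s-Y^s)}\geq\tfrac12\big(e^{m_jU^+}+e^{m_jU^-}\big)\,\E e^{-m_j\min(Y^+,Y^-)}.$$
Thus $V'+A_j\geq V^{(j)}(\pi)+\gamma_j$, which proves~(\ref{eqcomp2}).

Given $D=0$, the same argument shows $V'+A_j\geq\gamma_j$, also for $j=0$, while the vertex term without long edges is $\ln2$. Use the better of the bounds~(\ref{eqtwo}) on the event $D=0$, and the second one otherwise. This proves~(\ref{eqcomp1}).\qed

\subsection{Proof of Lemma~\ref{Lemma_aux}}

Let $b<1$ and define $V_b^{(j)}$ with $\psi_b$ in place of $\psi$. By compactness, $V^{(j)}_b+2r\cE_b$ has a minimizer among the trials with parameters $m_1,\ldots,m_L$. The proof of Lemma~\ref{Lemma_fix} applies to the vertex $Z^s=\one\{s=\sigma\}\prod_a\psi_b(s,x_{a1},x_{a2})$. So the minimizer has the same moments as the output of this vertex. By Lemma~\ref{Lemma_Po} and~(\ref{eqedge}) the functional depends only on the moments, and so the output is a minimizer too.

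This output takes the values $\pm1$ and is determined at step $j$. For such inputs $\psi_b^{m_j}=\psi_{b'}$, where $1-b'=(1-b)^{m_j}$. Let $\pi'$ be the $(j-1)$-step trial $\E_{j-1}x$ with parameters $m_i/m_j$, $i<j$. Carrying out step $j$ of~(\ref{eqrec}), we find that the minimum equals
$$\frac{\cP_{b'}(\pi')-\ln2}{m_j}\geq\frac{F_{L,b'}-\ln2}{m_j}.$$
The assertion follows by letting $b\to1$.\qed

\subsection{Proof of Lemma~\ref{Lemma_CP}}

Write $m=m_j$ and $m'=m_{j+1}$. Let $\Pi$ be $N$ times the law of $w_j$, and let $v(w)=1-e^{-m'w}$. By~(\ref{eqA}) and~(\ref{eqmu}), $\int v\,d\Pi=m'A_{j+1}\leq K$. Assume first that $m>0$. Since
$$G_m(w)-G_{m'}(w)=\int_0^we^{-mt}(1-e^{-(m'-m)t})\,dt\leq G_m(w)v(w),$$
we have $m(A_j-A_{j+1})\leq\beta:=\int(1-e^{-mw})v\,d\Pi$.

Let $M^\pm=e^{-mY^\pm}/\E e^{-mY^\pm}$ and $I=\int(1-e^{-mw/2})^2d\Pi$. Then
$$e^{m\gamma_j}=2-\E\min(M^+,M^-)\geq2-\big(\E\sqrt{M^+}\big)^2=2-e^{-I}.$$
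Thus the assumption gives $I=O_\kappa(1)$. By Cauchy--Schwarz, $\beta\leq2\sqrt{IK}=O_\kappa(\sqrt K)$.

Let $S$ be the sum of $v(w)$ over the Poisson process that defines $Y^+$. Reweighting by $M^+$ changes the intensity from $\Pi$ to $e^{-mw}\Pi$. For all intensities in between, $S$ has variance at most $K$ and mean within $\beta$ of $\E S$. Let $\bar S$ be $S-\E S$ truncated to $[-R,R]$, where $R=\beta+2\sqrt K+1$. By Chebyshev's inequality, adding a point $w$ raises $\bar S$ by the full amount $v(w)$ with probability at least $3/4$, and it never lowers $\bar S$. Interpolating linearly between the two intensities, we obtain
$$\tfrac34\beta\leq\E[(1-M^+)\bar S]\leq R\,\E|M^+-1|.$$
Finally, $e^{m\gamma_j}=1+\frac12\E|M^+-M^-|\geq1+\frac12\E|M^+-1|$, whence $\E|M^+-1|\leq4m\gamma_j$. Since $R=O_\kappa(\sqrt K)$, the assertion follows. For $j=0$, keep $\Pi$ and $m'$ fixed and let $m\to0$.\qed

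\section{The short edges: proof of Theorem~\ref{Thm_inf}}\label{Sec_inf}

\subsection{Outline}

Let $r=3/2+\eps$. In this section $o(1)$ refers to $\eps\to0$. All estimates are uniform in $L$ and in the parameters $m_j$. We fix a sufficiently large absolute constant $\lambda$. We first show that optimal trials exist and have small fields.

\begin{proposition}\label{Prop_min}
For small $\eps>0$ and every $L$, the infimum $F_L$ is attained by a trial $\pi$ with at most $L$ steps such that $\pi=T\pi$ and $\E e^{\lambda|h|}=1+o(1)$. Moreover, $F_{L,b}\to F_L$ as $b\to1$.
\end{proposition}

Suppose that $F_{L+1}=F_L$, and let $\pi$ be this trial. As long as $x$ does not depend on its last variable, delete the last step. Renaming the number of remaining steps $L$, we may assume that
\begin{equation}\label{eqopt}
\pi\mbox{ has $L$ steps and minimizes $\cP$ among all proper trials with at most $L+1$ steps.}
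\end{equation}

\begin{proposition}\label{Prop_RS}
If (\ref{eqopt}) holds, then $L\geq1$.
\end{proposition}

Put $m=m_L$, $\xi=h-\E_{L-1}h$ and $\Delta=\E\xi^2$. Then $0<\Delta=o(1)$. Let $X$ be either $\ln\Zv$ or $\ln\psi(x_1,x_2,x_3)$. With $W_j$ as in {\bf C2}, let $\varrho=W_1\cdots W_{L-1}$. For a set $A$ of inputs, let $W_A$ be the conditional expectation of $W_L$ given $\cF_{L-1}$ and the variables $\omega_L$ of the inputs in $A$. Define the relative entropy
$$\cD(A)=\E_{L-1}[W_A\ln W_A].$$
Let $A_u$ contain each input independently with probability $u$. Writing $\mathrm v$ and $\mathrm e$ for the two choices of $X$, set
$$f(u)=\E[\varrho_{\mathrm v}\cD_{\mathrm v}(A_u)]-2r\,\E[\varrho_{\mathrm e}\cD_{\mathrm e}(A_u)].$$

\begin{proposition}\label{Prop_f}
If (\ref{eqopt}) holds, then $f\leq0$ on $[0,1]$ and $f(0)=f'(0)=f(1)=f'(1)=0$.
\end{proposition}

\begin{proposition}\label{Prop_exp}
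There is a polynomial $P(u)=\sum_{i=0}^4a_iu^i$ such that $f/m^2-P$ and its derivative are $O(\Delta^{9/2})$ on $[0,1]$. For an absolute constant $y>0$,
$$a_3=-\Big(\frac m9+o(1)\Big)\Delta^3,\qquad\big(y-O(m)-o(1)\big)\Delta^4\leq a_4\leq O(\Delta^4).$$
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{Thm_inf}]
Assume that $F_{L+1}=F_L$. By Propositions~\ref{Prop_f} and~\ref{Prop_exp}, the cubic polynomial $P(u)-a_4u^2(1-u)^2$ and its derivative are $O(\Delta^{9/2})$ at $0$ and at $1$. Hence all its coefficients are $O(\Delta^{9/2})$. In particular $a_3=-2a_4+O(\Delta^{9/2})=O(\Delta^4)$, and so $m=o(1)$. But then
$$f(1/2)/m^2=a_4/16+O(\Delta^{9/2})\geq(y/16-o(1))\Delta^4>0$$
for all $\eps$ below an absolute constant. This contradicts Proposition~\ref{Prop_f}. Thus $F_{L+1}<F_L$. The remaining assertions follow from Lemmas~\ref{Lemma_int} and~\ref{Lemma_slack}.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop_min}}

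Let $1/2\leq b<1$ and let $\pi=\pi_b$ attain $F_{L,b}$. Then $\pi=T\pi$ by Lemma~\ref{Lemma_fix}. The estimates in the next three lemmas are uniform in $b$. We have
$$\psi_b(x_1,x_2,x_3)=(1-b/4)\big(1-\theta(x_1x_2+x_1x_3+x_2x_3)\big),\qquad\theta=\frac b{4-b}\leq\frac13.$$
Let $B(r)=\ln2+r\ln(1-b/4)$ be the value of the trial $x=0$. For leaves $\alpha,\alpha'$ let $q(\alpha,\alpha')=\E[x(\alpha)x(\alpha')]\in[0,1]$.

\begin{lemma}\label{Lemma_overlap}
For two samples from the cascade, $\E\av{q(\alpha,\alpha')^4}=O(\sqrt\eps)$.
\end{lemma}
\begin{proof}
Consider the signed model of density $3/2$ with $\lfloor\delta n\rfloor$ parity constraints, where $\delta=\sqrt\eps\leq1/3$. Its partition function has mean $\exp(nB(3/2)+O(1))$. Two uniform assignments have overlap $R$ with probability at most $\exp(-n(R^2/2+R^4/12))$. Therefore,
$$\frac{\E Z_b^2}{(\E Z_b)^2}\leq\sum_Re^{-n(R^2/2+R^4/12)}(1+3\theta^2R^2)^{3n/2}(1+R^4/4)^{\delta n}\leq n+1.$$
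By the Paley--Zygmund inequality and concentration, $\E\ln Z_b\geq nB(3/2)-o_n(n)$.

We compare this with the interpolation bound for $\pi$. Let $\nu_t$ be the output of the vertex with $\Po(3t)$ edges, where $3/2\leq t\leq r$. With probability at least $e^{-3\eps}$, raising the density from $t$ to $r$ adds no edge. So $\nu_r=T\pi$ is a mixture that contains $\nu_t$ with at least this weight, and $\nu_t\leq e^{3\eps}\pi$. Moreover, $\cE_b(\pi)=O(1)$ by Lemma~\ref{Lemma_slack}. Hence, by Lemma~\ref{Lemma_Po}, the value of $\pi$ at density $3/2$ is at most
$$\cP_b(\pi)+O(\eps)\leq B(r)+O(\eps)\leq B(3/2)+O(\eps).$$
Let $\Gamma=\cR[\ln(1+x_1x_2x_3x_4/2)]$. The vertex receives $\Po(4\delta)$ parity constraints, each of bounded effect. They change the vertex term by $4\delta\Gamma+O(\delta^2+\delta\eps)$, and their edge term is $-3\delta\Gamma$. Thus Lemma~\ref{Lemma_int} gives $\delta\Gamma\geq-O(\eps)$. On the other hand, the symmetry of the inputs yields $\Gamma\leq-\frac18\E\av{x_1x_2x_3x_4}^2=-\frac18\E\av{q^4}$.
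\end{proof}

Lemma~\ref{Lemma_overlap} says little about steps with $m_j$ close to one. The next lemma deals with them.

\begin{lemma}\label{Lemma_leaf}
We have $\bar q:=\E x^2=o(1)$.
\end{lemma}
\begin{proof}
Write $\psi_b(s,x_{a1},x_{a2})=(1-b/4)z_a(1+sy_a)$, where $z_a=1-\theta x_{a1}x_{a2}$ and $y_a=-\theta(x_{a1}+x_{a2})/z_a$. Let $\tilde Z=\frac12\sum_s\prod_az_a(1+sy_a)$, and let $x_0$ be the output. The polynomial $\tilde Z$ is affine in each input and has constant term $1$. A product of $k\geq1$ distinct inputs satisfies $\E\av{x_1\cdots x_k}^2=\E\av{q^k}=o(1)$. As $\E[\tilde Z|D]=1$, it follows that $\E|\av{\tilde Z}-1|=o(1)$. Since $\pi=T\pi$,
$$1-\bar q=\E\frac{\av{(1-x_0^2)\tilde Z}}{\av{\tilde Z}}=\E[(1-x_0^2)\tilde Z]+o(1)=\E\frac{\prod_az_a(1-y_a^2)}{\frac12\sum_s\prod_a(1+sy_a)}+o(1).$$
Negating both inputs of edge $a$ negates $y_a$ and preserves $z_a$. The last denominator has mean $1$ over these sign changes. By Jensen's inequality and $\E z_1=1$,
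$$1-\bar q\geq\exp(-3r\,\E[z_1y_1^2])-o(1).$$
Averaging over the relative sign of the two inputs, we find
$$\E[z_1y_1^2]=\E\frac{\theta^2(x_1^2+x_2^2+2\theta x_1^2x_2^2)}{1-\theta^2x_1^2x_2^2}\leq\E\frac{x_1^2+x_2^2+x_1^2x_2^2}9=\frac{2\bar q+\bar q^2}9.$$
Hence $1-\bar q\geq\exp(-\bar q-\bar q^2/2)-o(1)$. The assertion follows because $1-t<\exp(-t-t^2/2)$ on $(0,1]$.
\end{proof}

\begin{lemma}\label{Lemma_tail}
We have $\E e^{\lambda|h|}=1+o(1)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{Lemma_leaf}, $\delta:=\pr[|h|>1]=o(1)$. For $0\leq l\leq\lambda$ let $t(l)=\E[e^{l|h|}\one\{|h|>1\}]$. It suffices to show that $t(\lambda)=o(1)$. Write $\psi_a(s)=1-b\eta_{a1}^s\eta_{a2}^s$. The output field is $h_0=\sum_au_a$ with $u_a=\frac12\ln(\psi_a(+)/\psi_a(-))$. As $b<1$, each $u_a$ is bounded, so $t$ is finite and continuous.

Let $\av\cdot_G$ denote the Gibbs average over $(\alpha,s)$. Given $\alpha$, the color $s$ has the sign of $h_0$ with probability at least $1/2$. Thus $t\leq2\E\av{e^{lsh_0}\one\{|h_0|>1\}}_G$. Since $\psi_a(-s)\geq\max_i\eta^s_{ai}$, we have $su_a\leq\frac12\ln2+\min_i(-sh_{ai})_+$. Hence
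$$e^{lsu_a}\leq e^{2\lambda}(1+I_aE_a),\qquad I_a=\one\{-sh_{a1}>1\},\quad E_a=e^{l|h_{a2}|}\one\{|h_{a2}|>1\}.$$
Expand the product over $a$ as a sum over subsets $S\subset\{1,\ldots,D\}$. By Cauchy--Schwarz, $S=\emptyset$ contributes $O(\sqrt\delta)$.

For $S\neq\emptyset$ let $\av\cdot_S$ be the Gibbs average with $\psi_a(s)$ replaced by $\eta_{a1}^{-s}$ for all $a\in S$. Always $\psi_a(s)\geq\eta_{a1}^{-s}$, and $\psi_a(s)\leq2\eta_{a1}^{-s}$ if $I_a=1$. The new Gibbs measure is independent of the inputs $x_{a2}$, $a\in S$. Therefore,
$$\E\Big[\Big\langle\prod_{a\in S}I_aE_a\Big\rangle_G\,\Big|\,D\Big]\leq(2t)^{|S|}\,\E\Big[\Big\langle\prod_{a\in S}I_a\Big\rangle_S\,\Big|\,D\Big].$$
If $t\leq1$, the sets with $|S|\geq2$ thus contribute $O(t^2)$ in total. For $S=\{a\}$, let $p$ be the probability of $|h_{a1}|>1$ under the Gibbs measure without edge $a$. Then $\E[p|D]=\delta$. Since $\eta_{a1}^{-s}\geq1/(1+e^2)$ when $|h_{a1}|\leq1$, we have $\av{I_a}_S=O(p)$. In summary,
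$$t\leq O(\sqrt\delta+\delta t+t^2)\qquad\mbox{whenever }t\leq1.$$
As $t(0)=\delta$ and $t$ is continuous, $t(l)=O(\sqrt\delta)$ for all $l\leq\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_min}]
By Lemma~\ref{Lemma_tail}, all the $\pi_b$ lie in the set $\mathcal K$ of trials with $\E e^{\lambda|h|}\leq1+\delta_\eps$, for some $\delta_\eps=o(1)$. This set is compact if we admit $0\leq m_1\leq\cdots\leq m_L\leq1$. Removing degenerate steps preserves the bound, because $e^{\lambda|h|}$ is a convex function of $x$. Let $Z_{\mathrm v,b}$ be the soft version of $\Zv$. On $\mathcal K$, Jensen's inequality and~(\ref{eqpsilow}) give
$$0\leq\E\ln\frac{\av{Z_{\mathrm v,b}}}{\av{\Zv}}\leq2(1-b)\E[D/\Zv]=O(1-b),$$
and likewise for the edge term. So $\cP_b\to\cP$ uniformly on $\mathcal K$, and $\cP$ has a minimizer $\pi$ there. For every proper $L$-step trial $\pi'$,
$$\cP(\pi')=\lim_{b\to1}\cP_b(\pi')\geq\lim_{b\to1}F_{L,b}=\cP(\pi).$$
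Hence $\cP(\pi)=F_L=\lim F_{L,b}$. Finally, $T\pi$ is proper because $\E[\av{|h_0|\Zv}\av{1/\Zv}]<\infty$. Lemma~\ref{Lemma_fix} gives $\pi=T\pi$.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop_RS}}

From now on $b=1$ and $d=3r$. We view $X$ as a function of the fields $h_i$ of its inputs. It is even. Its second derivatives $J_{ij}=\partial_i\partial_jX(0)$ vanish for $i=j$, and for $i\neq j$,
\begin{equation}\label{eqJ}
J_{ij}=-1/3\mbox{ if $i,j$ belong to the same edge},\qquad J_{ij}=1/9\mbox{ otherwise}.
\end{equation}
Suppose that $L=0$. By~(\ref{eqJ}), the value of the trial $x=\pm t$ minus that of $x=0$ is
$$-\frac{t^4}2\Big(\frac d9+\frac{2d^2}{81}-\frac{2d}9\Big)+O(t^6)=\frac{d}{81}\Big(\frac92-d\Big)t^4+O(t^6).$$
This is negative for small $t$. So the support of $|h|$ contains some $h_*>0$.

Now move the sign of each input to a new step with a small parameter $m_1$. Let $\Var$ denote the variance over the signs, given $D$ and all $|h_i|$. The functional changes by
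\begin{equation}\label{eqRS}
\frac{m_1}2\big(\E\Var X_{\mathrm v}-2r\,\E\Var X_{\mathrm e}\big)+O(m_1^2).
\end{equation}
Consider the Fourier expansions in the signs. The function $X_{\mathrm e}$ is even in three signs, so its total influence is $2\Var X_{\mathrm e}$. For an edge $a$, we can write $X_{\mathrm v}$ as $\ln\psi(x_0,x_{a1},x_{a2})$ plus a term that does not involve $a$. Here $x_0$ is the output of the other edges, which has law $T\pi=\pi$. By the Mecke formula, the expected total influence of $X_{\mathrm v}$ is therefore $2d\cdot\frac23\E\Var X_{\mathrm e}=4r\,\E\Var X_{\mathrm e}$.

As $X_{\mathrm v}$ is even, its total influence is at least $2\Var X_{\mathrm v}$, with equality only if it has degree at most two. Take all $|h_i|=h_*$ and give both inputs of edge $a$ the sign $s_a$. Then $X_{\mathrm v}$ is a constant plus $\ln\cosh(u\sum_as_a)$ for some $u\neq0$. This is not quadratic for large $D$, since $\ln\cosh$ grows linearly. By continuity, the degree exceeds two with positive probability. Hence~(\ref{eqRS}) is negative for small $m_1$, contrary to~(\ref{eqopt}).\qed

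\subsection{Proof of Proposition~\ref{Prop_f}}

Replace the last step by two steps with parameters $m_-\leq m_+$ close to $m$. Using $\omega_0$, each input decides with probability $u$ to reveal its variable $\omega_L$ in the first of these steps. Otherwise it does so in the second. Let $\Phi(u,m_-,m_+)$ be the value of this trial. Then $\Phi(u,m,m)=\cP(\pi)$, and $\Phi\geq\cP(\pi)$ by~(\ref{eqopt}).

If $A$ is the set of early inputs, then
$$X_{L-1}=\frac1{m_-}\ln\E_{L-1}\Big[\E\big[e^{m_+X}\,\big|\,\cF_{L-1},(\omega_L^i)_{i\in A}\big]^{m_-/m_+}\Big].$$
At $m_-=m_+=m$ its partial derivatives are $\cD(A)/m^2$ and $(\cD(A_1)-\cD(A))/m^2$, where $A_1$ is the set of all inputs. Differentiating through the earlier steps of~(\ref{eqrec}) produces the weight $\varrho$. Hence, at this point,
$$\partial_{m_-}\Phi=f(u)/m^2,\qquad\partial_{m_+}\Phi=(f(1)-f(u))/m^2.$$
Since we may lower $m_-$, we get $f(u)\leq0$. Since we may move $m_-=m_+$ in either direction, $f(1)=0$. Clearly $f(0)=0$.

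At $(0,m_-,m)$ and at $(1,m,m_+)$ the trial is just $\pi$ with an idle step, so it is a fixed point of $T$. Varying $u$ mixes it with another trial. Thus~(\ref{eqvar}) shows that
$$\partial_u\Phi(0,m_-,m)=0\quad(m_-<m),\qquad\partial_u\Phi(1,m,m_+)=0\quad(m_+>m).$$
Differentiating in $m_-$ and in $m_+$, respectively, gives $f'(0)=f'(1)=0$. To justify the differentiations, note that given $D$ all terms are polynomials in $u$, and that their derivatives have expectation $e^{O(D)}$ by~(\ref{eqdens}) below.\qed

\subsection{Proof of Proposition~\ref{Prop_exp}}

We begin with bounds on the weights. Let $X$ be $\ln(\Zv/2)$ or $\ln\psi(x_1,x_2,x_3)$; in the latter case the sums and products over $a$ have one term. By~(\ref{eqpsilow}),
$$0\geq X_j\geq-\sum_a\big(\ln2+2\E_j\min(|h_{a1}|,|h_{a2}|)\big).$$
Moreover, $W_1\cdots W_k=\exp(m_kX_k-\sum_{j<k}(m_{j+1}-m_j)X_j)$. Let primes denote copies in which all variables $\omega_L$ are resampled. It follows that
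\begin{equation}\label{eqdens}
\varrho,\ \varrho W_L,\ \varrho W_LW_L'\ \leq\ \prod_ag_a,\qquad g_a=\min(g_{a1},g_{a2}),\quad g_{ai}=4\exp\Big(2\sum_{j<L}e_j\E_j|h_{ai}|\Big),
\end{equation}
for numbers $e_j\geq0$ with sum $2m\leq2$. By Jensen's inequality, $\E g_{ai}^k\leq4^k\E e^{4k|h|}\leq2\cdot4^k$ for $k\leq\lambda/4$. Also, $\E_jX\leq X_j\leq\ln\E_je^X$ shows that $\E|X_j-X(0)|=o(1)$ uniformly in $j$. Hence $\|\varrho-1\|_2=o(1)$.

The variance $\Delta$ may be far smaller than $\eps$. We therefore need moment bounds relative to $\Delta$.

\begin{lemma}\label{Lemma_hyp}
There is an absolute even integer $p\geq100$ such that $\|\xi\|_p=O(\sqrt\Delta)$.
\end{lemma}
\begin{proof}
Let $\zeta=h-h'$ and $N_k=\|\zeta\|_k$. An edge contributes
$$u(h_1,h_2)=\frac12\ln\frac{1-\eta_1^+\eta_2^+}{1-\eta_1^-\eta_2^-}$$
to the output field. Maximizing the derivative over $h_1$ gives
$$\Big|\frac{\partial u}{\partial h_1}\Big|\leq\chi(h_2):=\frac{2\cosh h_2-1}{2\cosh h_2+1}.$$
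Here $\chi\leq1$, and $\chi\leq0.6$ on $[-1,1]$. So $v=u(h_1,h_2)-u(h_1',h_2')$ satisfies $|v|\leq\chi(h_2)|\zeta_1|+\chi(h_1')|\zeta_2|$. By $\pi=T\pi$, (\ref{eqdens}) and the moment formula for Poisson sums,
$$N_p^p\leq\E\Big[\prod_ag_a\Big(\sum_a|v_a|\Big)^p\Big]=e^{d(\E g-1)}\sum_{\mathcal B}\prod_{B\in\mathcal B}d\,\E[g|v|^{|B|}].$$
Here $\mathcal B$ ranges over the partitions of $\{1,\ldots,p\}$, and $g=\min(g_1,g_2)$ is the weight of a single edge. The prefactor is at most $e^{35}$.

In the term with a single block, expand $|v|^p$ binomially. In each of the two pure powers, bound $g$ by the weight of the other input. By independence they contribute at most
$$2de^{35}\E[g_2\chi(h_2)^p]N_p^p\leq10e^{35}\big(8\cdot0.6^p+o(1)\big)N_p^p\leq\tfrac12N_p^p,$$
if $p$ is a large enough constant. In every other term each $\zeta_i$ occurs with exponent at most $p-1$ within a block. If $\lambda\geq8p$, H\"older's inequality bounds these terms by $O(N_{p-1/2}^p)$. Thus $N_p=O(N_{p-1/2})$. Since $N_{p-1/2}\leq N_2^tN_p^{1-t}$ for some $t=t(p)>0$, we get $N_p=O(N_2)$. Finally, $\|\xi\|_p\leq N_p$ and $N_2^2=2\Delta$.
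\end{proof}

\noindent{\bf\em The expansion.}
Write $h_i=\bar h_i+\xi_i$ and replace $\xi_i$ by $t_i\xi_i$ in the definition of $\cD(A)$, keeping $\varrho$ fixed. We expand $\cD(A)/m^2$ to total degree eight in the $t_i$ and evaluate at $t_i=1$.

Up to the term $-\sum_i\ln(2\cosh h_i)$, the function $X$ is the logarithm of a Laplace transform of $\pm1$ variables. So its partial derivatives of each positive order are bounded by absolute constants. With $\Lambda=m^{-1}\ln W_A$ we have
$$\frac{\cD(A)}{m^2}=\E_{L-1}\Big[\Lambda^2\int_0^1ze^{zm\Lambda}dz\Big].$$
The derivatives of $\Lambda$ are polynomials in $m$ and in conditional moments of derivatives of $X$ under the weights $e^{mX}$. In particular, no negative power of $m$ occurs. Put $S=\sum_i|\xi_i|$. Along the line $t_1=t_2=\cdots$, the ninth derivative is thus bounded by products of conditional moments of $S$, of total order nine, with weights $e^{O(S)}$. By H\"older's inequality, Lemma~\ref{Lemma_hyp} and~(\ref{eqdens}), the Taylor remainder times $\varrho$ has mean absolute value at most $e^{O(D+1)}\Delta^{9/2}$ given $D$, uniformly in $A$. Differentiating in $u$ costs a factor $O(D+1)$. Hence the remainder contributes $O(\Delta^{9/2})$ to $f/m^2$ and to its derivative.

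At $t_i=0$ the quantity $\cD(A)$ does not depend on whether $i\in A$, and its derivative in $t_i$ vanishes because $\E_{L-1}\xi_i=0$. So each variable in a monomial of the Taylor polynomial has exponent at least two. Moreover, the coefficient of the monomial depends on $A$ only through the membership of its variables. After averaging over $A_u$, a monomial in $k$ variables therefore yields a polynomial in $u$ of degree at most $k\leq4$. Its coefficient of $u^k$ is the alternating sum over the $2^k$ memberships. This defines $P$.

Only the monomials $t_i^2t_j^2t_k^2t_l^2$ contribute to $a_4$. Up to $O(\Delta^{7/2})$, only the monomials $t_i^2t_j^2t_k^2$ contribute to $a_3$. The coefficient of such a monomial is the product of the variances $\Delta_i=\E_{L-1}\xi_i^2$ of its variables, times a polynomial in $m$ and in the derivatives of $X$ at $\bar h$. The $\Delta_i$ are independent with mean $\Delta$, and $\|\Delta_i\|_2=O(\Delta)$. By Cauchy--Schwarz we may replace $\varrho$ by $1$ and $\bar h$ by $0$, at a cost of $o(\Delta^3)$ in $a_3$ and $o(\Delta^4)$ in $a_4$.

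\smallskip\noindent{\bf\em The cubic coefficient.}
At $\bar h=0$ the odd derivatives of $X$ vanish. Consider the coefficient of $t_i^2t_j^2t_k^2$ in $\cD(A)$ for $A\subset\{i,j,k\}$. Its part of order $m^2$ comes from $\frac{m^2}2\Var(\E[X|(\xi_l)_{l\in A}])$. The alternating sum of this part is $\frac{m^2}2(\partial_i\partial_j\partial_kX)^2\Delta_i\Delta_j\Delta_k=0$.

The remaining part is a multiple of $\Theta=m^3J_{ij}J_{jk}J_{ki}\Delta_i\Delta_j\Delta_k$. For $|A|=3$ it comes from $m^3/3$ times the third cumulant of $X$, and equals $2\Theta$. For $A=\{i,j\}$, averaging over $\xi_k$ changes $J_{ij}$ into $J_{ij}+mJ_{ik}J_{jk}\Delta_kt_k^2$, which contributes $\Theta$. For $|A|\leq1$ there is no contribution. The alternating sum is thus $2\Theta-3\Theta=-\Theta$.

It remains to sum $J_{ij}J_{jk}J_{ki}$ over triples, using~(\ref{eqJ}). On average the vertex has $4d^3/3$ triples of inputs from three different edges, and $2d^2$ triples that contain both inputs of one edge. The edge term has a single triple. As $d=9/2+o(1)$, we obtain
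$$\frac{4d^3}3\cdot\frac1{729}-2d^2\cdot\frac1{243}+2r\cdot\frac1{27}=\frac16-\frac16+\frac19+o(1).$$
Hence $a_3=-(m/9+o(1))\Delta^3$.

\smallskip\noindent{\bf\em The quartic coefficient.}
The edge term has only three inputs and does not contribute. For the vertex, the same computation with the variance shows that the alternating sum for $t_i^2t_j^2t_k^2t_l^2$ is
$$\Big(\tfrac12\big(\partial_i\partial_j\partial_k\partial_lX(0)\big)^2+O(m)\Big)\Delta_i\Delta_j\Delta_k\Delta_l.$$
For inputs from four different edges the fourth derivative equals $-2/81$. On average there are $2d^4/3$ such quadruples, and $O(1)$ quadruples in total. This yields both bounds on $a_4$.\qed

\end{document}
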